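\documentclass[a4paper,reqno]{amsart}
\usepackage{mathtools,amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Su}{\mathcal{S}}
\newcommand{\No}{\mathcal{N}}
\newcommand{\De}{\mathcal{D}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A sharp plane strain theorem in $GSBD$]{A sharp plane strain theorem in $GSBD$\\ and the minimality of straight crack fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

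\begin{document}
\begin{abstract}
We show that planar minimizers of the isotropic Griffith energy remain minimal among all three-dimensional cracks, for all cross-sections and boundary data, if and only if the Poisson ratio lies in $[0,1/4]$. For minimizers in the whole plane, the conclusion holds when it lies in $[0,1/3]$. In the latter range we prove that the straight opening crack front is a global minimizer in $\R^3$, both for Griffith's energy and for Barenblatt's cohesive energies.
\end{abstract}
\maketitle

\section{Introduction}

In the \textit{variational theory of fracture} of Francfort and Marigo~\cite{FM}, the crack is found together with the displacement by minimizing an energy. In linearized elasticity this energy is defined on Dal Maso's space $GSBD$~\cite{DM13}. For a homogeneous isotropic body $U\subset\R^d$, $d\in\{2,3\}$, it reads
\begin{equation}\label{eq:energy}
\En(u,U)=\int_U Q(e(u))\dd x+\Su(u,U),\qquad
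\Su(u,U)=\int_{J_u\cap U}g(|[u]|)\dd\Hh^{d-1}.
\end{equation}
Here $Q(E)=\lambda(\tr E)^2+2\mu|E|^2$, with $\mu>0$ and $3\lambda+2\mu>0$. The function $g\colon[0,\infty)\to[0,\infty)$ is concave, nondecreasing, and vanishes exactly at $0$. \textit{Griffith's law} is $g=\gamma\chi_{(0,\infty)}$, with $\gamma>0$. We call $g$ a \textit{cohesive law}~\cite{Bar,Dug} if it is Lipschitz and eventually constant. The Poisson ratio and the plane strain modulus are
\[
\nu=\frac{\lambda}{2(\lambda+\mu)}\in\Big(-1,\frac12\Big),\qquad Y=\frac{4\mu(\lambda+\mu)}{\lambda+2\mu}=\frac{2\mu}{1-\nu}.
\]

The compactness theorems of Chambolle and Crismale~\cite{CC-JEMS,CC-SNS,CC22} provide Griffith minimizers in every dimension. Much of the finer theory is planar, both for evolutions~\cite{Ch03,FS} and for regularity~\cite{BIL,FLS,LLN}. The planar functional is meant to describe a long cylinder in \textit{plane strain}, through the extension
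\[
\ol u(x_1,x_2,x_3)=(u(x_1,x_2),0).
\]
If the crack is prescribed, traction free and invariant along the axis, this is justified by convexity. A free crack, however, might lower the energy by varying along the axis. For the Mumford--Shah functional this is excluded by Fubini's theorem. In elasticity that argument needs $\lambda=0$, because $Q(e)$ contains the term $2\lambda e_{33}(e_{11}+e_{22})$, which has no sign. Reduced models have been derived for thin plates~\cite{BH,AT}, but we know of no such result for plane strain.

A related difficulty is the lack of examples. Bonnet and David~\cite{BD} proved that the scalar crack tip is a global Mumford--Shah minimizer (see also~\cite{DDF}), and crack fronts in higher dimension follow by slicing. In elasticity, crack fronts are expected among the global minimizers~\cite{LL}. Labourie, Lemenant and Nahon~\cite{LLN} showed that in the plane the opening crack tip is the only candidate with a connected crack and nonzero stress, and left its minimality open.

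We first determine exactly when plane strain is justified. Let $\Omega_D\subset\Omega\subset\R^2$ be bounded open sets. A function $u\in GSBD(\Omega)$ of finite energy is a \textit{planar minimizer} if $\En(u,\Omega)\le\En(w,\Omega)$ for all $w\in GSBD(\Omega)$ with $w=u$ in $\Omega_D$. We say that $\ol u$ is \textit{minimal in the cylinder} if, for every $U=\Omega\times(-M,M)$, one has $\En(\ol u,U)\le\En(v,U)$ for all $v\in GSBD(U)$ which agree with $\ol u$ in $\Omega_D\times(-M,M)$ and for $|x_3|$ close to $M$.

\begin{theorem}\label{thm:cyl}
{\rm(i)} If $0\le\nu\le1/4$, then for all $g$, $\Omega$, $\Omega_D$ and every planar minimizer $u$, the extension $\ol u$ is minimal in the cylinder.

{\rm(ii)} If $\nu\notin[0,1/4]$ and $g$ is Griffith's law, there are a polygon $\Omega$, a set $\Omega_D$ and a locally constant datum on $\Omega_D$ for which planar minimizers exist, and none of their extensions is minimal in the cylinder.
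\end{theorem}

In the absence of boundaries the range is larger. We call $u\colon\R^d\to\R^d$ an \textit{entire minimizer} if, for every ball $B$, it belongs to $GSBD(B)$, has finite energy in $B$, and satisfies $\En(u,B)\le\En(v,B)$ for all $v\in GSBD(B)$ with $\{v\ne u\}\Subset B$. Such a $v$, extended by $u$ outside $B$, is a \textit{competitor}. No topological condition is imposed on competitors.

\begin{theorem}\label{thm:entire}
Let $0\le\nu\le1/3$. If $u$ is an entire minimizer in $\R^2$, then $\ol u$ is an entire minimizer in $\R^3$.
\end{theorem}

We then turn to the basic solutions of fracture mechanics. Given a finite positive measure $\rho$ with compact support in $\R$, set, for $z=x_1+ix_2$ and $x_2>0$,
\begin{equation}\label{eq:front}
\begin{gathered}
f(z)=-i\int\sqrt{z-t}\dd\rho(t),\qquad h=\re f,\\
u_1=-\frac{(1-2\nu)\im f+x_2\partial_1h}{4(1-\nu)},\qquad
u_2=\frac h2-\frac{x_2\partial_2h}{4(1-\nu)}.
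\end{gathered}
\end{equation}
Extend $u_1$ evenly and $u_2$ oddly in $x_2$. These are Westergaard's opening fields~\cite{Wes}.

\begin{theorem}\label{thm:front}
Let $0\le\nu\le1/3$, and let $g$ be Griffith's law or any cohesive law. There is $\rho$ such that the extension $\ol u$ of~\eqref{eq:front} jumps on the half-plane $\{x_1<0,\ x_2=0\}$ and is an entire minimizer in $\R^3$. Every other competitor has strictly larger energy. For Griffith's law, $\rho$ is the point mass $4\sqrt{\gamma/(\pi Y)}$ at the origin.
\end{theorem}

Thus Irwin's crack front cannot be improved by waviness, segmentation, branching or microcracking. Likewise, the flat process zone postulated by Barenblatt and Dugdale is optimal among all crack patterns. We do not know whether Theorems~\ref{thm:entire} and~\ref{thm:front} hold for $\nu\notin[0,1/3]$.

The positive results come from slicing. We restrict a competitor to planes with a random slope, whose variance is the Poisson ratio. This reproduces the term without sign exactly. For Theorem~\ref{thm:front} we slice once more, along lines, and reach a scalar problem in $H^{1/2}(\R)$. That step combines classical tools: Flamant's solution, Crofton's formula, the Plancherel formula for the ray transform~\cite{Sha}, and a Weierstrass field of translates as in~\cite{AAC}. By contrast, the scalar crack tip has no calibration~\cite{CP} in the sense of~\cite{ABDM}. The counterexample uses the surface instability of a clamped layer, which is known in the physics of adhesion~\cite{SS}, and a bundle of brittle fibres to produce softening.

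Section~\ref{sec:prelim} fixes the notation and describes oblique sections. Theorems~\ref{thm:cyl} and~\ref{thm:entire} are proved in Section~\ref{sec:plane}, and Theorem~\ref{thm:front} in Section~\ref{sec:front}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $x=(x',x_3)$ for points of $\R^3$, and $\widehat F(k)=\int F(x)e^{-ik\cdot x}\dd x$. The form $Q$ is extended to complex symmetric matrices as a Hermitian form. A rigid motion is an affine map with skew-symmetric gradient. For a unit vector $\tau\in\R^2$,
\begin{equation}\label{eq:Y}
\min\{Q(M): M \text{ symmetric } 2\times2,\ M\tau\cdot\tau=t\}=Y|t|^2.
\end{equation}

We recall some facts from~\cite{DM13}. A measurable $v\colon U\to\R^d$ is in $GBD(U)$ if there is a finite measure $\Lambda$ such that $|\mathrm D_\xi(\varphi(v\cdot\xi))|\le\Lambda$ for all unit vectors $\xi$ and all $\varphi\in C^1(\R)$ with $|\varphi|\le1/2$, $0\le\varphi'\le1$. It is in $GSBD(U)$ if moreover, for every $\xi$, almost all slices $t\mapsto v(y+t\xi)\cdot\xi$ are in $SBV_{\rm loc}$. The jump set $J_v$ is countably rectifiable, and we denote its normal by $n_v$. For each $\xi\neq 0$, almost every slice has derivative $e(v)\xi\cdot\xi$. Its jumps lie on $J_v$, where they equal $[v]\cdot\xi$ if $n_v$ is oriented so that $n_v\cdot\xi>0$.

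Two further results are needed, only for Theorem~\ref{thm:cyl}(ii).
\begin{itemize}
\item[(A)] Let $R\subset\R^2$ be a rectangle and $u_N\in GSBD(R)$, with $e(u_N)$ bounded in $L^2$ and $\Hh^1(J_{u_N})\to0$. Along a subsequence, there are rigid motions $a_N$ and $u\in H^1(R;\R^2)$ such that $u_N-a_N\to u$ a.e.\ and $e(u_N)\rightharpoonup e(u)$. This is the case of \cite[Theorem~1.1]{CC-SNS} and \cite[Theorem~1.1, Remark~3.1]{CC22} in which the limit partition is trivial and the limit has no jump.
\item[(B)] There is $c_0$ with the following property~\cite{CCS}. If $q\subset\R^2$ is a square of side $r$ and $u\in GSBD(q)$, with $e(u)\in L^2$ and $\Hh^1(J_u)<\infty$, there are $\omega\subset q$ and a rigid motion $a$ such that
\[
|\omega|\le c_0\Hh^1(J_u)^2,\qquad\int_{q\setminus\omega}|u-a|^2\dd x\le c_0r^2\int_q|e(u)|^2\dd x.
\]
\end{itemize}

Averages with respect to a probability measure are denoted by $\Ex$. If $X,Z\ge0$ are random variables, $t>0$ and $\Ex X^2\le t^2$, then
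\begin{equation}\label{eq:jensen}
\Ex[g(X)Z]\le g(t)\,(\Ex Z^2)^{1/2}.
\end{equation}
Indeed, $g(s)\le g_0+g_1s$ for some $g_0,g_1\ge0$, with equality at $s=t$, and one applies the Cauchy--Schwarz inequality to both terms.

\subsection{Oblique sections in $GSBD$}
For $a\in\R^2$, let $A=A_a\colon\R^2\to\R^3$ be the map $Az=(z,a\cdot z)$, so that $A^T\zeta=\zeta'+\zeta_3a$. For $c\in\R$, $B\subset\R^3$ and a vector field $v$, put
\[
B_{a,c}=\{z: Az+ce_3\in B\},\qquad v_{a,c}(z)=A^Tv(Az+ce_3).
\]
The useful feature of this definition is that $\ol u_{a,c}=u$ for all $a$ and $c$.

\begin{lemma}\label{lem:sections}
Let $U\subset\R^3$ be bounded and open, let $v\in GSBD(U)$ have finite energy, and let $a\in\R^2$. For a.e.\ $c$ one has $v_{a,c}\in GSBD(U_{a,c})$ and $e(v_{a,c})(z)=A^Te(v)(Az+ce_3)A$. Moreover, for every Borel set $B\subset U$,
\[
\int_\R\Su(v_{a,c},B_{a,c})\dd c=\int_{J_v\cap B}g(|A^T[v]|)\,|A^Tn_v|\dd\Hh^2.
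\]
\end{lemma}
\begin{proof}
Restrictions to subspaces are studied in~\cite{DM13}; we recall the argument. The map $(z,c)\mapsto Az+ce_3$ has determinant $1$. By the coarea formula, $\Gamma_c=(J_v)_{a,c}$ is countably rectifiable for a.e.\ $c$, and the measure $\Hh^1|_{\Gamma_c}\dd c$ corresponds to $|A^Tn_v|\,\Hh^2|_{J_v}$. Since $g(t)\ge g(1)\min(t,1)$, the measure
\[
\Lambda_c=|A^Te(v)A|\,\mathcal L^2+\min(|A^T[v]|,1)\,\Hh^1|_{\Gamma_c}
\]
is finite for a.e.\ $c$.

The slices of $v_{a,c}$ in a direction $\xi$ are slices of $v$ in the direction $A\xi$. Hence, for a.e.\ $c$, the bound $|\mathrm D_\xi(\varphi(v_{a,c}\cdot\xi))|\le\Lambda_c$ holds for a countable dense set of unit vectors $\xi$. By lower semicontinuity it holds for all of them. Almost every line in a given direction meets $\Gamma_c$ in a countable set, so the slices have no Cantor part and $v_{a,c}\in GSBD$. Comparing derivatives and jumps of the slices, in the countably many directions, identifies $e(v_{a,c})$. It also shows that, up to $\Hh^1$-null sets, $J_{v_{a,c}}\subset\Gamma_c$ and $|[v_{a,c}]|=|A^T[v]|$ on $\Gamma_c$.
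\end{proof}

When $\nu\ge0$ we shall take $a$ random, with a rotation invariant law such that
\begin{equation}\label{eq:variance}
\Ex\,a\otimes a=\nu I.
\end{equation}
Then $\Ex|A^T\zeta|^2=|\zeta|^2-(1-2\nu)\zeta_3^2\le|\zeta|^2$. Lemma~\ref{lem:sections} and~\eqref{eq:jensen} give
\begin{equation}\label{eq:surface}
\Ex\int_\R\Su(v_{a,c},B_{a,c})\dd c\le\int_{J_v\cap B}g(|[v]|)\sqrt{1-(1-2\nu)(n_v\cdot e_3)^2}\dd\Hh^2\le\Su(v,B),
\end{equation}
with equality throughout for $v=\ol u$.

\section{Proof of the plane strain theorems}\label{sec:plane}

We compare the bulk energy with that of the sections, pointwise in Subsection~\ref{sub:cyl} and in Fourier variables in Subsection~\ref{sub:entire}. Subsection~\ref{sub:counter} contains the counterexample.

\subsection{Minimality in cylinders}\label{sub:cyl}
Let $0\le\nu\le1/4$, that is, $0\le\lambda\le\mu$. Let $a$ be uniformly distributed on the circle $|a|^2=2\nu$, so that~\eqref{eq:variance} holds. Given a symmetric $3\times3$ matrix $E$, denote by $E'$ its upper $2\times2$ block and put $s=(E_{13},E_{23})$. Then
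\[
A^TEA=E'+(a\otimes s+s\otimes a)+E_{33}\,a\otimes a .
\]
The odd moments of $a$ vanish and $2\nu(\lambda+\mu)=\lambda$. Therefore
\begin{align*}
\Ex\,Q(A^TEA)&=Q(E')+2\lambda E_{33}\tr E'+4\nu^2(\lambda+2\mu)E_{33}^2+4\nu(\lambda+3\mu)|s|^2,\\
Q(E)&=Q(E')+2\lambda E_{33}\tr E'+(\lambda+2\mu)E_{33}^2+4\mu|s|^2 .
\end{align*}
Subtracting, we find
\begin{equation}\label{eq:pointwise}
Q(E)-\Ex\,Q(A^TEA)=(\lambda+2\mu)\Big((1-4\nu^2)E_{33}^2+2\,\frac{\mu-\lambda}{\lambda+\mu}\,|s|^2\Big)\ge0,
\end{equation}
with equality for $E=e(\ol u)$.

Let $v$ be admissible in $U=\Omega\times(-M,M)$, with finite energy, and extend it by $\ol u$ to $\Omega\times\R$. For every $a$ and a.e.\ $c$, the section $v_{a,c}$ belongs to $GSBD(\Omega)$. It equals $u$ in $\Omega_D$ and outside $U_{a,c}$. By~\eqref{eq:surface} and~\eqref{eq:pointwise},
\[
\En(v,U)-\En(\ol u,U)\ge\Ex\int_\R\big(\En(v_{a,c},\Omega)-\En(u,\Omega)\big)\dd c\ge0.
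\]
This proves Theorem~\ref{thm:cyl}(i).

\begin{remark}
The inequalities used above are pointwise. The result therefore persists if the two densities in~\eqref{eq:energy} are multiplied by nonnegative Borel weights depending on $x'$, for competitors whose unweighted energy is finite. In particular the toughness may vanish on a pre-existing crack $\Gamma\times\R$ with $\Hh^1(\Gamma)<\infty$. Hence, for $0\le\nu\le1/4$, the planar quasistatic evolutions of~\cite{FS} are at all times stable against three-dimensional competitors.
\end{remark}

\subsection{Entire minimizers}\label{sub:entire}
In the whole plane, the compatible part of a strain perturbation can be removed at no cost. For a symmetric matrix field $F\in L^2(\R^2)$, set
\[
\No(F)=\frac{Y}{(2\pi)^2}\int_{\R^2}|\widehat F(k)\tau(k)\cdot\tau(k)|^2\dd k,\qquad\tau(k)=\frac{k^\perp}{|k|}.
\]
The orthogonal complement of $\{e(\varphi):\varphi\in C_c^\infty(\R^2;\R^2)\}$ consists of the divergence free symmetric fields. Their Fourier transforms are the multiples of $\tau\otimes\tau$. So the closure of this set is $\{G:\widehat G\tau\cdot\tau=0\}$, and~\eqref{eq:Y} gives
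\begin{equation}\label{eq:relax}
\No(F)=\inf_{\varphi\in C_c^\infty}\int_{\R^2}Q(F+e(\varphi))\dd x.
\end{equation}

Let $u$ be a planar displacement of locally finite energy, with stress $\sigma=\lambda\tr e(u)I+2\mu e(u)$. For a competitor $w$ of finite energy in a ball $B$, put $F=e(w)-e(u)$ and
\[
\De(w)=2\int\sigma:F\dd x+\No(F)+\Su(w,B)-\Su(u,B).
\]
If $u$ is an entire minimizer, then $\operatorname{div}\sigma=0$ in $\R^2$. Comparing $u$ with $w+\varphi$ and using~\eqref{eq:relax}, we obtain
\begin{equation}\label{eq:Dpos}
\De(w)\ge0\quad\text{for every competitor $w$ of finite energy.}
\end{equation}

We now change the law of $a$. For $\nu=1/3$ it is the rotation invariant law with
\[
\operatorname{Prob}(|a|^2>r)=(1+3r/4)^{-3},\qquad r\ge0,
\]
for which $\Ex|a|^2=2/3$. For $0\le\nu<1/3$ we use this law with probability $3\nu$, and take $a=0$ otherwise. Again~\eqref{eq:variance} holds.

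\begin{lemma}\label{lem:symbol}
Let $0\le\nu\le1/3$ and $k\in\R^3$, with $k'\ne0$ and $k_3\ne0$. Put $\zeta=A\tau(A^Tk)$. Then $Y\,\Ex|M\zeta\cdot\zeta|^2\le Q(M)$ for every complex symmetric $3\times3$ matrix $M$.
\end{lemma}
\begin{proof}
We may assume that $M$ is real and, by rotation and scaling, that $k=(1,0,t)$. Let $m_{ij}$, $i,j\in\{1,2\}$, be the entries of $M$ in the orthonormal basis of $k^\perp$ formed by $e_2$ and $(-1,0,1/t)/\sqrt{1+t^{-2}}$. Minimizing $Q$ over the other entries gives
\begin{equation}\label{eq:planestress}
Q(M)\ge Y\big(m_{11}^2+m_{22}^2+2\nu m_{11}m_{22}+2(1-\nu)m_{12}^2\big).
\end{equation}
We show that $\Ex|M\zeta\cdot\zeta|^2$ is at most the expression in brackets. Both are affine in $\nu$. For $\nu=0$ one has $\zeta=\pm e_2$ and the claim is clear. So let $\nu=1/3$.

Identify $A^Tk$ with the complex number $1+w$, where $w=t(a_1+ia_2)$, and let $\phi$ be its argument. Since $\zeta\cdot k=0$, we have $\pm\zeta=\cos\phi\,e_2+\sin\phi\,(-1,0,1/t)$. The law of $\phi$ is symmetric, so
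\[
\Ex|M\zeta\cdot\zeta|^2=p_0m_{11}^2+p_1(2m_{11}m_{22}+4m_{12}^2)+p_2m_{22}^2,\qquad p_j=(1+t^{-2})^j\,\Ex[\cos^{4-2j}\phi\,\sin^{2j}\phi].
\]
Let $X=\min(|w|^2,1)$. Expand $e^{2i\phi}=(1+w)/(1+\ol w)$ and its square in powers of $\ol w$ if $|w|<1$, and of $1/\ol w$ if $|w|>1$. On a circle $|w|=\text{const}$, the mean of $e^{2i\phi}$ is then $1-X$, and that of $e^{4i\phi}$ is $1-4X+3X^2$. Hence the means of $\cos^4\phi$, $\cos^2\phi\sin^2\phi$ and $\sin^4\phi$ are
\[
1-X+\tfrac38X^2,\qquad\tfrac12X-\tfrac38X^2,\qquad\tfrac38X^2 .
\]
With $y=(1+3/(4t^2))^{-1}\in(0,1)$, the law of $a$ gives $\Ex X=(y+y^2)/2$ and $\Ex X^2=y^2$. Also $1+t^{-2}=(4-y)/(3y)$. Thus
\[
p_0=1-\frac y2-\frac{y^2}8,\qquad p_1=\frac{(4-y)(2-y)}{24},\qquad p_2=\frac{(4-y)^2}{24}.
\]
In particular $1-p_0\ge y/2$, $1-p_2\ge1/3$ and $0\le1/3-p_1\le y/4$. The difference between the bracket in~\eqref{eq:planestress} and $\Ex|M\zeta\cdot\zeta|^2$ is
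\[
(1-p_0)m_{11}^2+(\tfrac13-p_1)(2m_{11}m_{22}+4m_{12}^2)+(1-p_2)m_{22}^2 .
\]
It is nonnegative because $y^2/16\le y/6$.
\end{proof}

Let $v$ be a competitor of finite energy for $\ol u$ in a ball $B\subset\R^3$, and put $E=e(v)-e(\ol u)$. For every $a$ and a.e.\ $c$, the section $v_{a,c}$ is a competitor for $u$, with strain perturbation $F_{a,c}(z)=A^TE(Az+ce_3)A$. The Fourier transform of $(z,c)\mapsto E(Az+ce_3)$ at the point $(A^Tk,k_3)$ is $\widehat E(k)$. By Plancherel's theorem and Lemma~\ref{lem:symbol},
\begin{equation}\label{eq:quadratic}
\Ex\int_\R\No(F_{a,c})\dd c=\frac{Y}{(2\pi)^3}\int_{\R^3}\Ex|\widehat E(k)\zeta\cdot\zeta|^2\dd k\le\int Q(E)\dd x.
\end{equation}
The stress $\ol\sigma$ of $\ol u$ is block diagonal, with blocks $\sigma$ and $\nu\tr\sigma$. By~\eqref{eq:variance} this says that $\ol\sigma=\Ex\,A\sigma A^T$, whence
\begin{equation}\label{eq:linear}
\int\ol\sigma:E\dd x=\Ex\int_\R\int_{\R^2}\sigma:F_{a,c}\dd z\dd c.
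\end{equation}
Since $Q(e(v))-Q(e(\ol u))=2\ol\sigma:E+Q(E)$, formulas~\eqref{eq:surface}, \eqref{eq:quadratic} and~\eqref{eq:linear} yield
\begin{equation}\label{eq:transfer}
\En(v,B)-\En(\ol u,B)\ge\Ex\int_\R\De(v_{a,c})\dd c.
\end{equation}
The minimality of $u$ has not been used in this inequality. Together with~\eqref{eq:Dpos}, it proves Theorem~\ref{thm:entire}.

\subsection{Construction of a counterexample}\label{sub:counter}
Assume that $\nu\notin[0,1/4]$, that is, $\lambda(\mu-\lambda)<0$. Multiplying displacements by a constant amounts to changing $\gamma$, so we may choose $\gamma$ freely.

\smallskip
\noindent\textit{Step 1: a clamped layer.}
Let $\Sigma_d=\{x\in\R^d:0<x_2<1\}$, and let $\mathcal V_d$ be the space of $H^1$ vector fields on $\Sigma_d$ which vanish on $\{x_2=0\}$. We claim that there are $\beta>0$, an interval $I=(-L,L)$ and $V\in\mathcal V_3$ such that
\begin{subequations}
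\begin{align}
\int_{\Sigma_2}Q(e(w))\dd x&\ge\beta\int_Iw_2(x_1,1)^2\dd x_1\qquad\text{for all }w\in\mathcal V_2,\label{eq:stable}\\
\int_{\Sigma_3}Q(e(V))\dd x&<\beta\int_{I\times\R}V_2(x_1,1,x_3)^2\dd x_1\dd x_3.\label{eq:unstable}
\end{align}
\end{subequations}

For $k\in\R$, let $K(k)$ be the supremum of $|\varphi_2(1)|^2$ over all $\varphi\in H^1((0,1);\mathbb C^2)$ with $\varphi(0)=0$ and
\[
\mathcal A_k(\varphi):=\int_0^1Q\big(e(\varphi(x_2)e^{ikx_1})\big)\dd x_2\le1.
\]
Korn's inequality on a square clamped on one side gives $\mathcal A_k(\varphi)\ge c\int_0^1(|\varphi'|^2+k^2|\varphi|^2)$. Since $\mathcal A_k$ is a polynomial in $k$, the function $K$ is real analytic. It is even and tends to $0$ at infinity. By Plancherel's theorem and isotropy, for $d=2,3$ and $p\in L^2(\R^{d-1})$,
\begin{equation}\label{eq:compliance}
\max_{w\in\mathcal V_d}\Big(2\int_{\{x_2=1\}}p\,w_2-\int_{\Sigma_d}Q(e(w))\Big)=(2\pi)^{1-d}\int_{\R^{d-1}}K(|k|)\,|\widehat p(k)|^2\dd k.
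\end{equation}

One has $K(0)=1/(\lambda+2\mu)$. Take $\varphi=(ik\vartheta(x_2),x_2)$, with $\vartheta(0)=0$ and $\vartheta'=\frac\lambda\mu(1-x_2)-x_2$. Then
\begin{align*}
\mathcal A_k(\varphi)&=\lambda+2\mu+k^2\int_0^1\big(\mu(\vartheta'+x_2)^2-2\lambda\vartheta\big)\dd x_2+O(k^4)\\
&=\lambda+2\mu+\frac{\lambda(\mu-\lambda)}{3\mu}\,k^2+O(k^4).
\end{align*}
So $K_*=\max K$ exceeds $K(0)$, and it is attained on a finite set $Z$ with $0\notin Z$. Let $2j$ be the largest order of vanishing of $K_*-K$ on $Z$, attained at $k_*>0$.

If $p\in L^2(\R)$ is supported in $I$, then $|\widehat p|^2\le2L\|p\|_2^2$. For a small constant $c_1$, at most half of the mass of $|\widehat p|^2$ thus lies within distance $c_1/L$ of $Z$. Hence, for $d=2$ and $L$ large, \eqref{eq:compliance} is at most $\|p\|_2^2/\beta$, where
\[
1/\beta:=K_*-c_2L^{-2j}
\]
and $c_2>0$ does not depend on $L$. The choice $p=\beta w_2(\cdot,1)\chi_I$ gives~\eqref{eq:stable}.

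For $d=3$, take $p=\chi(x_1/L)\chi(x_3/L^2)\cos(k_*x_3)$, with a nonzero $\chi\in C_c^\infty(-1,1)$. Since
\[
K_*-K\Big(\sqrt{k_1^2+k_3^2}\Big)\le C\big(k_1^2+\big||k_3|-k_*\big|\big)^{2j},
\]
the quantity~\eqref{eq:compliance} is at least $(K_*-CL^{-4j})\|p\|_2^2$. This exceeds $\|p\|_2^2/\beta$ for $L$ large. The maximizer $V$ then satisfies~\eqref{eq:unstable}, because $2pV_2-p^2/\beta\le\beta V_2^2$. The claim is proved.

By density we may assume that $V$ is smooth on $\ol\Sigma_3$, and vanishes near $\{x_2=0\}$ and outside $\{|x_1|,|x_3|<L'-1\}$, for some $L'>L$.

\smallskip
\noindent\textit{Step 2: a comb.}
Fix $\kappa\in(0,2\beta)$ so small that
\begin{equation}\label{eq:gain}
\int_{\Sigma_3}Q(e(V))\dd x+\int_{I\times\{1\}\times\R}\Big(\frac{\mu\kappa}Y|V|^2-\beta V_2^2\Big)\dd\Hh^2<0.
\end{equation}
Put $T=\kappa^{-1/2}$ and $D=\kappa T/(2\beta+\kappa)<T/2$. After multiplying $V$ by a constant, we may assume that $|V|\le D$. Let $\eta$ be the uniform probability on $\{t:||t|-T|\le D\}$, and set
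\[
\Phi(t)=\min(\kappa t^2,1),\qquad\phi(y)=\int\Phi(t-y)\dd\eta(t).
\]
The distribution $\Phi''$ consists of the function $2\kappa\chi_{(-T,T)}$ and of two point masses $-2\kappa T$ at $\pm T$. Hence $\phi''=\kappa-\kappa T/D=-2\beta$ on $(-D,D)$. For $|y|>D$, at most one of the points $y\pm T$ lies in the support of $\eta$, so $\phi''(y)\ge-\kappa T/(2D)\ge-2\beta$. Since $\phi$ is even and $C^1$,
\begin{equation}\label{eq:phi}
\phi(y)\ge\phi(0)-\beta y^2\quad\text{for all }y,\qquad\text{with equality for }|y|\le D.
\end{equation}

Fix a sequence $(t_i)_{i\ge1}$ in the support of $\eta$ which is equidistributed with respect to $\eta$. For a large integer $N$, put
\[
r=2L/N,\qquad\varepsilon=N^{-1/2},\qquad\ell=\varepsilon Y/\kappa,\qquad\gamma=1/\varepsilon.
\]
Divide $I$ into consecutive intervals $P_1,\dots,P_N$ of length $r$, with centres $s_i$. Let $I_i$ be the open interval with centre $s_i$ and length $\varepsilon r$. Equidistribution gives
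\begin{equation}\label{eq:equi}
r\sum_{i=1}^N G(s_i,t_i)\to\int_I\int G(s,t)\dd\eta(t)\dd s\qquad\text{for every continuous }G.
\end{equation}

The polygon $\Omega$ is the union of the rectangle $R=(-L'-1,L'+1)\times(-1,1)$ and of the teeth $T_i=I_i\times[1,1+2\ell)$. We prescribe the displacement $0$ on $R\setminus([-L',L']\times[0,1])$, and $t_ie_2$ on $I_i\times(1+\ell,1+2\ell)$. This defines $\Omega_D$ and the datum, which extends to a Lipschitz function on $\Omega$. Planar minimizers exist by~\cite{FS,CC-JEMS}. Let $u_N$ be any of them, and let $m_N$ be its energy. Breaking all the teeth shows that $m_N\le2L$.

\smallskip
\noindent\textit{Step 3: the planar lower bound.} We prove that
\begin{equation}\label{eq:liminf}
\liminf_{N\to\infty}m_N\ge2L\,\phi(0).
\end{equation}
Pass to a subsequence which realizes the lower limit. As $\Hh^1(J_{u_N})\le2L\varepsilon\to0$, we can apply (A) in $R$. Because of the Dirichlet condition, the rigid motions converge and can be dropped. So $u_N\to u$ a.e.\ in $R$ and $e(u_N)\rightharpoonup e(u)$, where $u$ extends by zero to an element of $\mathcal V_2$.

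Let $y=u_2(\cdot,1)$, and let $y_N(s)$ be the limit of the slice $u_N(s,x_2)\cdot e_2$ as $x_2\uparrow1$. Outside a set of $s\in I$ of measure at most $2L\varepsilon$, this slice has no jump, and then
\begin{equation}\label{eq:trace}
|y_N(s)-u_N(s,x_2)\cdot e_2|^2\le(1-x_2)\int_{x_2}^1|e(u_N)(s,t)|^2\dd t.
\end{equation}
The same bound holds for $u$. It follows that $y_N\to y$ in measure on $I$.

Let $q_i=P_i\times(1-r,1)$, let $\ol y_i$ be the mean of $y$ on $P_i$, and put
\[
l_i=\Hh^1(J_{u_N}\cap(q_i\cup T_i)),\qquad b_i=\frac{l_i}\varepsilon+\int_{T_i}Q(e(u_N))\dd x.
\]
If $l_i\ge\varepsilon r$, then $b_i\ge r\ge r\Phi(t_i-\ol y_i)$. Let $\mathcal G$ be the set of the other indices.

For $i\in\mathcal G$, (B) gives a set $\omega_i\subset q_i$ with $|\omega_i|\le c_0\varepsilon^2r^2$, and a rigid motion. The second component of this motion is an affine function $z_i$ of $x_1$ alone. Let $S_i$ be the set of $s\in P_i$ for which the line $\{x_1=s\}$ misses $J_{u_N}\cap(q_i\cup T_i)$ and meets $\omega_i$ in length at most $r/2$. Then $|P_i\setminus S_i|\le l_i+2c_0\varepsilon^2r$, which is at most $r/2$ for $N$ large. For a.e.\ $s\in S_i$, \eqref{eq:trace} holds within $q_i$. Averaging it over the points of the line in $q_i\setminus\omega_i$, and using (B), we get
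\begin{equation}\label{eq:roots}
\sum_{i\in\mathcal G}\int_{S_i}|y_N-z_i|^2\dd s\le Cr\sum_{i\in\mathcal G}\int_{q_i}|e(u_N)|^2\dd x\le Cr.
\end{equation}

For a.e.\ $s\in I_i\cap S_i$, the slice goes from $y_N(s)$ to $t_i$ over a length $\ell$, without jumping. By~\eqref{eq:Y}, it carries an energy at least $Y(t_i-y_N(s))^2/\ell\ge\Phi(t_i-y_N(s))/\varepsilon$. Since $\Phi$ is Lipschitz and bounded by $1$,
\[
b_i\ge\frac1\varepsilon\int_{I_i}\Phi(t_i-z_i)\dd s-2c_0\varepsilon r-\frac C\varepsilon\int_{I_i\cap S_i}|y_N-z_i|\dd s.
\]
By~\eqref{eq:roots}, the sum over $\mathcal G$ of the two error terms is $O(\varepsilon+\sqrt{r/\varepsilon})$, which tends to $0$. Next, $z_i-\ol y_i$ is affine and $|S_i|\ge r/2$. Therefore
\[
\sum_{i\in\mathcal G}r\min\Big(1,\sup_{P_i}|z_i-\ol y_i|\Big)\le C\sum_{i\in\mathcal G}\int_{S_i}\min\big(1,|z_i-y_N|+|y_N-y|+|y-\ol y_i|\big)\dd s\to0.
\]
We conclude that $\sum_ib_i\ge r\sum_i\Phi(t_i-\ol y_i)-o(1)$. The last sum tends to $\int_I\phi(y)$, by~\eqref{eq:equi} and an approximation of $y$ in $L^1$ by continuous functions. Hence
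\[
\liminf_{N\to\infty}m_N\ge\int_RQ(e(u))\dd x+\int_I\phi(y)\dd s.
\]
Now~\eqref{eq:liminf} follows from~\eqref{eq:phi} and~\eqref{eq:stable}.

\smallskip
\noindent\textit{Step 4: a better crack in three dimensions.}
We define $v$ on $\Omega\times(-L',L')$. It equals the datum over $\Omega_D$, and $V$ over the rest of $R$. Divide $(-L',L')$ into intervals of length between $\sqrt\varepsilon$ and $2\sqrt\varepsilon$. Cut the free parts $I_i\times(1,1+\ell)\times\R$ of the teeth at all the endpoints of these intervals. This costs $O(\gamma\varepsilon\ell/\sqrt\varepsilon)=o(1)$, and divides the teeth into pieces. Below, $V$ is evaluated at $(x_1,1,x_3)$.

If $\kappa(t_i-V_2)^2\ge1$ at the centre of a piece, we set $v=t_ie_2$ on that piece. The crack at its root costs at most $\gamma\varepsilon r=r$ per unit length in $x_3$.

On the other pieces, with $\theta=(x_2-1)/\ell$ and $\chi(\theta)=\min(1,\theta/\varepsilon,(1-\theta)/\varepsilon)$, we set
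\[
v=(1-\theta)V+\theta t_ie_2-\frac\lambda{\lambda+2\mu}\,\chi(\theta)\,\frac{x_1-s_i}\ell\,(t_i-V_2)\,e_1 .
\]
There is no jump at $\theta=0$ or $\theta=1$. Since $\ell\to0$ and $r/\ell\to0$, we have, uniformly,
\[
\ell\,e(v)=(t_i-V_2)\Big(e_2\otimes e_2-\frac{\lambda\chi(\theta)}{\lambda+2\mu}e_1\otimes e_1\Big)-(V_1e_1+V_3e_3)\odot e_2+o(1),
\]
where $\odot$ is the symmetrized tensor product. The energy of such a piece per unit length in $x_3$ is thus
\[
r\Big(\kappa(t_i-V_2)^2+\frac{\mu\kappa}Y(V_1^2+V_3^2)+o(1)\Big).
\]

Extend $v$ periodically in $x_3$. By~\eqref{eq:equi}, its energy per period is at most
\[
\int_{\Sigma_3}Q(e(V))\dd x+\int_{I\times\{1\}\times(-L',L')}\Big(\phi(V_2)+\frac{\mu\kappa}Y|V|^2\Big)\dd\Hh^2+o(1).
\]
By~\eqref{eq:gain}, \eqref{eq:phi} and~\eqref{eq:liminf}, this is strictly less than $2L'm_N$ for $N$ large. Fix such an $N$, and replace $\ol u_N$ by $v$ on $n$ consecutive periods. The gain is proportional to $n$, while the two end sections cost at most $2\gamma|\Omega|$. For $n$ large the energy decreases, so $\ol u_N$ is not minimal in the cylinder. This proves Theorem~\ref{thm:cyl}(ii).

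\section{Proof of the minimality of straight fronts}\label{sec:front}

By~\eqref{eq:transfer}, minimality follows if we find $\rho$ such that $\De\ge0$ for the field~\eqref{eq:front}. We choose $\rho$ in Subsection~\ref{sub:profile}, solve a scalar problem in Subsection~\ref{sub:line}, and bound $\De$ by that problem in Subsection~\ref{sub:shadows}. Throughout, $b=Y/4$.

\subsection{Construction of the profile}\label{sub:profile}
We write $h_1,h_2$ for the partial derivatives of $h$. In the upper half-plane, $h>0$ and $h_1<0$. The boundary values of $h$ and $h_2$ are
\[
\delta(s)=\int\sqrt{(t-s)_+}\dd\rho(t),\qquad q(s)=\frac12\int_{\{t<s\}}\frac{\mathrm d\rho(t)}{\sqrt{s-t}},
\]
and $h_2$ is the Poisson integral of $q$. Since $|\nabla u|\le C\int|z-t|^{-1/2}\dd\rho(t)$, the field $u$ is in $H^1$ of every upper or lower half-disc. Its jump across the axis is $\delta e_2$. For $x_2>0$, differentiation of~\eqref{eq:front} gives
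\[
\sigma_{11}=b(h_2+x_2\partial_2h_2),\qquad\sigma_{12}=-b\,x_2\partial_1h_2,\qquad\sigma_{22}=b(h_2-x_2\partial_2h_2).
\]
Insert the Poisson kernel and substitute $s=x_1-mx_2$. This gives Flamant's representation
\begin{equation}\label{eq:flamant}
\sigma(x)=b\int_\R q(x_1-mx_2)\,\xi_m\otimes\xi_m\dd P(m),\qquad\xi_m=(m,1),\quad\mathrm dP=\frac2\pi\frac{\mathrm dm}{(1+m^2)^2}.
\end{equation}
By symmetry it also holds for $x_2<0$. Note that $P$ is a probability measure and $\int\xi_m\otimes\xi_m\dd P=I$.

For Griffith's law we take $\rho$ as in Theorem~\ref{thm:front}. For a cohesive law we solve Barenblatt's equation.

\begin{lemma}\label{lem:profile}
For every cohesive law there is $\rho$, with a compactly supported density in $L^{3/2}(\R)$, such that $\delta$ is strictly decreasing on $(-\infty,0]$, vanishes on $[0,\infty)$, and
\begin{equation}\label{eq:barenblatt}
2b\,q(s)=g'(\delta(s))\qquad\text{for a.e.\ }s<0.
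\end{equation}
\end{lemma}
\begin{proof}
Write $g(t)=2b\int\min(t,w)\dd\theta(w)$, where $\theta$ is a finite positive measure on some interval $(0,w_0]$. For $\alpha>0$ let $\rho_\alpha$ have density $\frac2\pi(t+\alpha)^{-1/2}$ on $(-\alpha,0)$. The corresponding functions $\delta_\alpha,q_\alpha$ are those of Dugdale. They satisfy $q_\alpha=\chi_{(-\alpha,0)}$ on the negative axis, and $\delta_{l\alpha}(ls)=l\delta_\alpha(s)$ for $l>0$. Each $\delta_\alpha$ is strictly decreasing on $(-\infty,0]$ and vanishes on $[0,\infty)$.

Put $d_\alpha=w_0\delta_\alpha/\delta_\alpha(-1)$ for $\alpha>0$, and $d_0(s)=w_0\sqrt{-s}$. The map $\alpha\mapsto d_\alpha$ is continuous from $[0,1]$ to $C([-1,0])$. For a probability $\eta$ on $[0,1]$, the function $d^\eta=\int d_\alpha\dd\eta(\alpha)$ is a decreasing homeomorphism of $[-1,0]$ onto $[0,w_0]$. Define $\alpha_\eta(w)$ by $d^\eta(-\alpha_\eta(w))=w$. Normalize the measure $\delta_{\alpha_\eta(w)}(-1)\dd\theta(w)$ to have mass $1$, and let $\eta'$ be its image under $\alpha_\eta$.

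Weak convergence of $\eta$ implies uniform convergence of $d^\eta$, hence of $\alpha_\eta$. So $\eta\mapsto\eta'$ is weakly continuous, and it has a fixed point $\eta$ by the Schauder--Tychonoff theorem. For this $\eta$, there is $l>0$ such that $d^\eta=l\int\delta_{\alpha_\eta(w)}\dd\theta(w)$ on $[-1,0]$.

Take $\rho=\int\rho_{l\alpha_\eta(w)}\dd\theta(w)$. Its density is in $L^{3/2}$ by Minkowski's inequality. Moreover $\delta(ls)=d^\eta(s)$ on $[-1,0]$, so that $\delta(-l\alpha_\eta(w))=w$. For $s<0$ we obtain
\[
q(s)=\theta(\{w:-l\alpha_\eta(w)<s\})=\theta(\{w>\delta(s)\}),
\]
which is~\eqref{eq:barenblatt}.
\end{proof}

\subsection{A problem on the line}\label{sub:line}
For a compactly supported $\psi\in H^{1/2}(\R)$, put $\|\psi\|_{1/2}^2=\frac1{2\pi}\int|k|\,|\widehat\psi|^2\dd k$ and
\[
\mathcal I(\psi)=b\|\psi\|_{1/2}^2-2b\int_\R q\psi\dd s+\int_\R\big(g(|\delta+\psi|)-g(\delta)\big)\dd s.
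\]

\begin{lemma}\label{lem:line}
One has $\mathcal I(\psi)\ge0$, with equality only for $\psi=0$.
\end{lemma}
\begin{proof}
We use coordinates $(s,y)$ in the upper half-plane. Let $W$ be the imaginary part of a primitive of $(f')^2=(h_1-ih_2)^2$, so that
\[
\partial_sW=-2h_1h_2,\qquad\partial_yW=h_1^2-h_2^2 .
\]
Normalize $W$ to vanish on the positive real axis.

For Griffith's law, $bW=-\frac\gamma\pi\arg z$, and $h^2/y$ is a positive multiple of $\tan(\frac12\arg z)$. For a cohesive law, $|f'(s+iy)|\le\int|s-t|^{-1/2}\dd\rho(t)$, and this bound is in $L^3_{\rm loc}(\R)$ by Young's inequality. So $W$ extends continuously to the axis. There $b\,\partial_sW=-2b\,\delta'q=-(g\circ\delta)'$ by~\eqref{eq:barenblatt}, and hence $bW=-g(\delta)$.

In both cases $W$ is bounded on bounded sets, and $bW(s,y)\to-g(\delta(s))$ as $y\to0$, for $s\ne0$. In both cases we also have the following property, for any bounded function $X(y)$ and any $t\ge0$:
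\begin{equation}\label{eq:boundary}
h(X(y),y)=t+o(\sqrt y)\ \text{ as }y\to0\quad\Longrightarrow\quad\liminf_{y\to0}bW(X(y),y)\ge-g(t).
\end{equation}
For a cohesive law this follows from continuity. For Griffith's law it is trivial if $t>0$. If $t=0$, then $h^2/y\to0$, which forces $\arg z\to0$.

Let $\Psi$ be the Poisson integral of $\psi$. It satisfies $\int|\nabla\Psi|^2=\|\psi\|_{1/2}^2$, and is $O(1/|z|)$ at infinity. Let $\chi_R$ be a standard cut-off between $B_R$ and $B_{2R}$, with $R$ large, and set $H=h+\chi_R\Psi$. By Green's formula,
\begin{equation}\label{eq:green}
\int(|\nabla H|^2-|\nabla h|^2)=\int|\nabla(\chi_R\Psi)|^2-2\int_\R q\psi\dd s\ \longrightarrow\ \|\psi\|_{1/2}^2-2\int_\R q\psi\dd s
\end{equation}
as $R\to\infty$. The boundary term is justified because $h_2(\cdot,y)\to q$ in $L^{3/2}_{\rm loc}$ and $\Psi(\cdot,y)\to\psi$ in $L^3$.

The translates $h^t(s,y)=h(s-t,y)$ increase from $0$ to $+\infty$ as $t$ runs through $\R$. For $j>2R$, put $H_j=\min(\max(|H|,h^{-j}),h^j)$. Then $H_j(s,y)=h(X(s,y),y)$, where $X$ is locally Lipschitz in $\{y>0\}$, $|X-s|\le j$, and $X=s$ outside $B_{2R}$. Let $G(s,y)=2\int_0^sh_1(t,y)^2\dd t$. The chain rule gives
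\[
|\nabla H_j|^2=h_1(X,y)^2\,|\nabla X-e_1|^2+\frac{\partial}{\partial s}\big[G(X,y)\big]-\frac{\partial}{\partial y}\big[W(X,y)\big].
\]
Subtract the same identity for $X=s$, and integrate over $\{y>\varepsilon\}$:
\[
\int_{\{y>\varepsilon\}}(|\nabla H_j|^2-|\nabla h|^2)=\int_{\{y>\varepsilon\}}h_1(X,y)^2|\nabla X-e_1|^2+\int_{-2R}^{2R}\big(W(X(s,\varepsilon),\varepsilon)-W(s,\varepsilon)\big)\dd s.
\]

For a.e.\ $s\in(-2R,2R)$ the function $H_j(s,\cdot)$ is in $H^1(0,1)$, so $H_j(s,y)=H_j(s,0)+o(\sqrt y)$. Also $H_j(s,0)\le|\delta+\psi|(s)$, since $\delta(s+j)=0$. Letting $\varepsilon\to0$, we deduce from~\eqref{eq:boundary} and Fatou's lemma that
\[
b\int(|\nabla H_j|^2-|\nabla h|^2)+\int_\R\big(g(|\delta+\psi|)-g(\delta)\big)\dd s\ge b\int h_1(X,y)^2|\nabla X-e_1|^2 .
\]
We have $|\nabla H_j|^2\le|\nabla H|^2+|\nabla h^j|^2+|\nabla h^{-j}|^2$, and $\nabla h^{\pm j}\to0$ uniformly on bounded sets. Let $j\to\infty$, and then $R\to\infty$. By~\eqref{eq:green},
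\[
\mathcal I(\psi)\ge b\int_{\{h+\Psi\ne0\}}h_1(X,y)^2|\nabla X-e_1|^2\ge0,
\]
where $X$ is now defined by $h(X,y)=|h+\Psi|(s,y)$.

If $\mathcal I(\psi)=0$, then $h+\Psi=\pm h^t$ for some $t$ on a nonempty open set, hence everywhere by analyticity. Thus $\delta+\psi=\pm\delta(\cdot-t)$. Since $\psi$ has compact support, and $\delta$ is positive and strictly decreasing on the negative axis, this forces $\psi=0$.
\end{proof}

\subsection{Reduction to the line}\label{sub:shadows}
Let $w$ be a competitor of finite energy for $u$ in $B=B_R\subset\R^2$, and let $F=e(w)-e(u)$. For $m\in\R$ define the compactly supported function
\[
\psi_m(s)=-\int_\R F(se_1+t\xi_m)\,\xi_m\cdot\xi_m\dd t.
\]
Its Fourier transform is $-\widehat F(k,-km)\xi_m\cdot\xi_m$. The map $(k,m)\mapsto(k,-km)$ has Jacobian $|k|$, and $\tau(k,-km)=\pm\xi_m/|\xi_m|$. Together with~\eqref{eq:flamant}, this gives
\begin{equation}\label{eq:ray}
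\No(F)=b\int\|\psi_m\|_{1/2}^2\dd P(m),\qquad\int\sigma:F\dd x=-b\iint q\,\psi_m\dd s\dd P(m).
\end{equation}
Fubini's theorem applies in the second identity because $q\ge0$ and $\tr\sigma\in L^2_{\rm loc}$.

On almost every line $se_1+\R\xi_m$, the function $(w-u)\cdot\xi_m$ is in $SBV$ and has compact support. The only jump of $u\cdot\xi_m$ on this line is $\delta(s)$. Therefore $\delta(s)+\psi_m(s)$ is the sum of the jumps of $w\cdot\xi_m$ on the line. Outside $B$, a jump can occur only at $se_1$, where it equals $\delta(s)$. Since $g$ is countably subadditive,
\begin{equation}\label{eq:subadd}
g(|\delta+\psi_m|(s))-g(\delta(s))\le\sum_{J_w\cap B\cap(se_1+\R\xi_m)}g(|[w]\cdot\xi_m|)\ -\ g(\delta(s))\chi_{(-R,R)}(s).
\end{equation}
By the area formula, the integral in $s$ of the right-hand side is
\[
\int_{J_w\cap B}g(|[w]\cdot\xi_m|)\,|n_w\cdot\xi_m|\dd\Hh^1-\Su(u,B).
\]
By~\eqref{eq:jensen} and $\int\xi_m\otimes\xi_m\dd P=I$, its mean with respect to $P$ is at most $\Su(w,B)-\Su(u,B)$. Using~\eqref{eq:ray} and Lemma~\ref{lem:line}, we conclude that
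\begin{equation}\label{eq:final}
\De(w)\ge\int\mathcal I(\psi_m)\dd P(m)\ge0.
\end{equation}
By~\eqref{eq:transfer}, $\ol u$ is an entire minimizer.

It remains to discuss equality. Suppose first that $\De(w)=0$. Then $\psi_m=0$ for a.e.\ $m$, so that
\begin{equation}\label{eq:equality}
\No(F)=0,\qquad\int\sigma:F\dd x=0,\qquad\Su(w,B)=\Su(u,B).
\end{equation}
Moreover~\eqref{eq:subadd} is an equality for a.e.\ $(m,s)$. For $s>0$, this means that $w\cdot\xi_m$ has no jump on the line. If in addition $F=0$, it follows that $(w-u)(x)\cdot\xi_m=0$ for a.e.\ $(x,m)$ with $x_1-mx_2>0$, and therefore $w=u$.

Now let $v$ be a competitor for $\ol u$ with the same energy. By~\eqref{eq:transfer} and~\eqref{eq:final}, $\De(v_{a,c})=0$ for a.e.\ $(a,c)$, so these sections satisfy~\eqref{eq:equality}. By~\eqref{eq:linear} and~\eqref{eq:surface}, we have $\int\ol\sigma:E=0$, and the surface energy of $v$ is at least that of $\ol u$. Hence $\int Q(E)=0$, and equality holds in~\eqref{eq:surface}.

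In particular $n_v\cdot e_3=0$ almost everywhere on $J_v$. On almost every line parallel to $e_3$, the function $v_3$ then has no jump, zero derivative and compact support, so $v_3=0$. Finally $E=0$ gives $F_{a,c}=0$, and so $v_{a,c}=u$ for a.e.\ $(a,c)$. Thus $v=\ol u$, and Theorem~\ref{thm:front} is proved.

\begin{remark}
For Griffith's law, prescribe the moving datum $\ol u(x-te_1)$ outside a bounded open set of $\R^3$, with initial crack $J_{\ol u}$. The jump sets of these translates increase with $t$. By Theorem~\ref{thm:front}, for any time discretization, each incremental problem of~\cite{FM} has the current translate as its only solution. Straight propagation is thus a consequence of minimality.
\end{remark}

\begin{remark}
The same computation gives an isoperimetric inequality for cracks, for every $\nu$. If $w\in GSBD$ has compact support in $\R^2$ and finite Griffith energy, then
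\begin{equation}\label{eq:iso}
\Big(\int\tr e(w)\dd x\Big)^2\le\frac\pi{2Y}\,\Hh^1(J_w)^2\int Q(e(w))\dd x.
\end{equation}
Indeed, with $F=e(w)$ one has $\int\tr F=-\iint\psi_m\dd s\dd P$. The function $\psi_m$ vanishes outside a set of measure at most $l_m=\int_{J_w}|n_w\cdot\xi_m|\dd\Hh^1$, and $\int l_m^2\dd P\le\Hh^1(J_w)^2$. Symmetric rearrangement does not increase $\|\cdot\|_{1/2}$, and the half-Laplacian of $\sqrt{(l^2/4-s^2)_+}$ equals $1$ on $(-l/2,l/2)$. Hence $(\int\psi_m)^2\le\frac\pi8l_m^2\|\psi_m\|_{1/2}^2$. Now~\eqref{eq:iso} follows from the Cauchy--Schwarz inequality, \eqref{eq:ray} and~\eqref{eq:relax}.

The constant is approached by cut-offs of the field of a pressurized segment, which has opening $\sqrt{(1-s^2)_+}$, volume $\pi/2$ and elastic energy $\pi Y/8$. So, among all planar cracks of given length, connected or not, the segment opens the largest volume under a given pressure.
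\end{remark}

\begin{thebibliography}{99}

\bibitem{AAC} {\sc G.~Alberti, L.~Ambrosio, and X.~Cabr\'e}, {\em On a long-standing conjecture of E.~De Giorgi: symmetry in 3D for general nonlinearities and a local minimality property}, Acta Appl. Math., 65 (2001), pp.~9--33.

\bibitem{ABDM} {\sc G.~Alberti, G.~Bouchitt\'e, and G.~Dal Maso}, {\em The calibration method for the Mumford--Shah functional and free-discontinuity problems}, Calc. Var. Partial Differential Equations, 16 (2003), pp.~299--333.

\bibitem{AT} {\sc S.~Almi and E.~Tasso}, {\em Brittle fracture in linearly elastic plates}, Proc. Roy. Soc. Edinburgh Sect. A, 153 (2023), pp.~68--103.

\bibitem{BH} {\sc J.-F.~Babadjian and D.~Henao}, {\em Reduced models for linearly elastic thin films allowing for fracture, debonding or delamination}, Interfaces Free Bound., 18 (2016), pp.~545--578.

\bibitem{BIL} {\sc J.-F.~Babadjian, F.~Iurlano, and A.~Lemenant}, {\em Partial regularity for the crack set minimizing the two-dimensional Griffith energy}, J. Eur. Math. Soc., 24 (2022), pp.~2443--2492.

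\bibitem{Bar} {\sc G.~I.~Barenblatt}, {\em The mathematical theory of equilibrium cracks in brittle fracture}, Adv. Appl. Mech., 7 (1962), pp.~55--129.

\bibitem{BD} {\sc A.~Bonnet and G.~David}, {\em Cracktip is a global Mumford--Shah minimizer}, Ast\'erisque, 274 (2001).

\bibitem{CCS} {\sc F.~Cagnetti, A.~Chambolle, and L.~Scardia}, {\em Korn and Poincar\'e--Korn inequalities for functions with a small jump set}, Math. Ann., 383 (2022), pp.~1179--1216.

\bibitem{CP} {\sc M.~Carioni and G.~Patrini}, {\em A non-zero gap for the planar Mumford--Shah convex lifting and the nonexistence of crack-tip calibrations}, arXiv:2611.26245 (2026).

\bibitem{Ch03} {\sc A.~Chambolle}, {\em A density result in two-dimensional linearized elasticity, and applications}, Arch. Ration. Mech. Anal., 167 (2003), pp.~211--233.

\bibitem{CC-JEMS} {\sc A.~Chambolle and V.~Crismale}, {\em Compactness and lower semicontinuity in $GSBD$}, J. Eur. Math. Soc., 23 (2021), pp.~701--719.

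\bibitem{CC-SNS} {\sc A.~Chambolle and V.~Crismale}, {\em Equilibrium configurations for nonhomogeneous linearly elastic materials with surface discontinuities}, Ann. Sc. Norm. Super. Pisa Cl. Sci.; arXiv:2006.00480.

\bibitem{CC22} {\sc A.~Chambolle and V.~Crismale}, {\em A general compactness theorem in $G(S)BD$}, arXiv preprint (October 2022).

\bibitem{DM13} {\sc G.~Dal Maso}, {\em Generalised functions of bounded deformation}, J. Eur. Math. Soc., 15 (2013), pp.~1943--1997.

\bibitem{DDF} {\sc F.~Deangelis, C.~De Lellis, and M.~Focardi}, {\em A remark on the global minimality of the cracktip}, arXiv:2610.33900 (2026).

\bibitem{Dug} {\sc D.~S.~Dugdale}, {\em Yielding of steel sheets containing slits}, J. Mech. Phys. Solids, 8 (1960), pp.~100--104.

\bibitem{FM} {\sc G.~A.~Francfort and J.-J.~Marigo}, {\em Revisiting brittle fracture as an energy minimization problem}, J. Mech. Phys. Solids, 46 (1998), pp.~1319--1342.

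\bibitem{FLS} {\sc M.~Friedrich, C.~Labourie, and K.~Stinson}, {\em An epsilon-regularity result for Griffith almost-minimizers in the plane}, arXiv:2310.07670 (2023).

\bibitem{FS} {\sc M.~Friedrich and F.~Solombrino}, {\em Quasistatic crack growth in 2d-linearized elasticity}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire, 35 (2018), pp.~27--64.

\bibitem{LL} {\sc C.~Labourie and A.~Lemenant}, {\em Uniform concentration property for Griffith almost-minimizers}, arXiv:2312.03614 (2023).

\bibitem{LLN} {\sc C.~Labourie, A.~Lemenant, and M.~Nahon}, {\em Regularity of planar Griffith minimizers with connected cracks through a monotonicity formula}, arXiv:2611.09562 (2026).

\bibitem{Sha} {\sc V.~A.~Sharafutdinov}, {\em Integral geometry of tensor fields}, VSP, Utrecht, 1994.

\bibitem{SS} {\sc V.~Shenoy and A.~Sharma}, {\em Pattern formation in a thin solid film with interactions}, Phys. Rev. Lett., 86 (2001), pp.~119--122.

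\bibitem{Wes} {\sc H.~M.~Westergaard}, {\em Bearing pressures and cracks}, J. Appl. Mech., 6 (1939), pp.~A49--A53.

\end{thebibliography}

\end{document}
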